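\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\rot}{rot}

\begin{document}

\title{Failure of QWEP for the Reduced C*-algebra of $\SL_n(\bb Z)$ in High Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 Mathematics Subject Classification. Primary 46L05, 46L10; Secondary 22D25, 22D55, 37A15.}
\thanks{Key words. QWEP, relative weak injectivity, Connes' embedding problem, arithmetic group, property (T).}

\begin{abstract}
We prove that the reduced C*-algebra of $\SL_n(\bb Z)$ is not QWEP for $n\geq 12$, although its group von Neumann algebra is Connes embeddable. Thus it is not relatively weakly injective in any QWEP C*-algebra. The proof rests on an exact criterion for the Connes embeddability of certain traces on groups of integer matrices. Such a trace is given by an invariant measure on a torus, and it is embeddable if and only if that measure is a weak limit of finitely supported measures which are asymptotically invariant in norm. This also yields an explicit non-embeddable trace on the reduced C*-algebra of a subgroup of $\SL_{14}(\bb Z)$.
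\end{abstract}

\maketitle

A C*-algebra is called QWEP if it is a quotient of a C*-algebra with Lance's weak expectation property \cite{Lance}. Kirchberg conjectured that all C*-algebras are QWEP, and proved that this amounts to a positive solution of Connes' embedding problem \cite{Kirchberg}. The conjecture was refuted by Ji, Natarajan, Vidick, Wright and Yuen \cite{MIP}. More recently Alekseev, Liu and Thom \cite{ALT}, completing the argument of \cite{Thom}, obtained groups whose von Neumann algebras are not QWEP. These counterexamples were built for the purpose. They leave open whether QWEP holds for classical algebras, such as the reduced C*-algebras of arithmetic groups.

\smallskip

If $\Gamma$ is a countable linear group then $L(\Gamma)$ is QWEP, because finitely generated linear groups are residually finite. For $C^*_r(\Gamma)$ much more is required: every \textit{tempered} representation, that is, every representation weakly contained in the regular one, must generate a QWEP von Neumann algebra. The usual bridge between the two algebras is relative weak injectivity. A C*-subalgebra $\cl A\subseteq \cl B$ is \textit{relatively weakly injective} (w.r.i.) in $\cl B$ if the embedding $\cl A\subseteq\cl A^{**}$ extends to a unital completely positive map on $\cl B$, and then QWEP descends from $\cl B$ to $\cl A$. This is how one sees that the reduced C*-algebra of a free group, and hence of $\SL_2(\bb Z)$, is QWEP. In his survey \cite{Ozawa}, Ozawa recorded that the question is open for groups such as $\SL_3(\bb Z)$. We show that in high rank the answer is negative.

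\begin{theorem}\label{main}
For every $n\geq 12$ the C*-algebra $C^*_r(\SL_n(\bb Z))$ is not QWEP.
\end{theorem}

We know of no earlier example among linear groups. Our method does not decide the cases $3\leq n\leq 11$.

\smallskip

The obstruction lives on a block triangular subgroup. Let $\Lambda=\bb Z^5$, with basis $e_0,\dots,e_4$, and let $G=\{g\in\SL_5(\bb Z): ge_0=e_0\}$. For a subgroup $H\leq \SL_m(\bb Z)$ put
\begin{equation}\label{P}
P=\left\{\begin{pmatrix} g&*&*\\ 0&s&*\\ 0&0&{}^th^{-1}\end{pmatrix}: g\in G,\ s\in \SL_3(\bb Z),\ h\in H\right\}\leq \SL_{m+8}(\bb Z),
\end{equation}
where the stars are arbitrary integer blocks. Let $Z\cong\bb Z^m$ be the normal subgroup of those elements which differ from the identity only in the first row of the upper right block. The group $P$ acts on $Z$, and on the torus $\widehat Z\cong\bb T^m$, through $H$. Each $H$-invariant probability measure $\mu$ on $\widehat Z$ gives a tracial state $\tau_\mu$ on $C^*_r(P)$ by
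\[
\tau_\mu(\gamma)=\int\theta(\gamma)\,d\mu(\theta)\quad(\gamma\in Z),\qquad \tau_\mu(\gamma)=0\quad(\gamma\notin Z).
\]
A trace is called \textit{Connes embeddable} if the von Neumann algebra of its GNS representation has a trace preserving embedding into a tracial ultraproduct of matrix algebras. For the traces $\tau_\mu$ this can be decided completely. The norm of a measure is its total variation.

\begin{theorem}\label{criterion}
The following are equivalent for an $H$-invariant probability measure $\mu$ on $\widehat Z$:
\begin{enumerate}
\item $\tau_\mu$ is Connes embeddable;
\item $\mu$ is the weak limit of finitely supported probability measures $\mu_j$ such that $\|h\mu_j-\mu_j\|\to0$ for every $h\in H$;
\item $\tau_\mu$ is an amenable trace on the full C*-algebra $C^*(P)$.
\end{enumerate}
\end{theorem}

Condition (2) fails for the uniform measure on a small two-dimensional sphere, placed in $\bb T^6$ along an irrational direction. This gives:

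\begin{theorem}\label{trace}
There are a free subgroup $H\leq\SL_6(\bb Z)$ of rank two and an explicit measure $\mu$ such that, for the corresponding group $P\leq \SL_{14}(\bb Z)$, the trace $\tau_\mu$ on $C^*_r(P)$ is not Connes embeddable.
\end{theorem}

To pass from $14$ to $12$ we shall allow infinite measures. Theorem \ref{main} has the following consequences. The second one uses Kavruk's characterization of w.r.i.\ inclusions by tight Riesz interpolation \cite{Kavruk}. As there, $x<y$ means that $y-x\geq\delta1$ for some $\delta>0$.

\begin{corollary}\label{cor}
Let $\Gamma$ be a discrete group which contains a copy of a finite index subgroup of $\SL_{12}(\bb Z)$, and let $\cl A=C^*_r(\Gamma)$. Then:
\begin{enumerate}
\item $\cl A$ is not QWEP;
\item for every unital inclusion of $\cl A$ in a QWEP C*-algebra $\cl B$ there are $k$ and self-adjoint $x_1,x_2,y_1,y_2,y_3\in M_k(\cl A)$ such that
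$x_1,x_2<b<y_1,y_2,y_3$
has a self-adjoint solution $b$ in $M_k(\cl B)$ but none in $M_k(\cl A)$;
\item the Banach space $\cl A^*$ is not finitely representable in the trace class.
\end{enumerate}
\end{corollary}

This covers, for $n\geq12$, all finite index subgroups of $\SL_n(\bb Z)$, $\mathrm{PSL}_n(\bb Z)$ and $\mathrm{Sp}_{2n}(\bb Z)$, as well as $\SL_n(R)$ for every commutative ring $R$ of characteristic zero.

\smallskip

The main point is (1)$\Rightarrow$(2) in Theorem \ref{criterion}. A matrix model determines the eigenvalues of $Z$ only up to small errors, and this gives no more than approximate invariance of the spectral measures in the weak topology. We remove the errors. The model is cut into cells, and to each cell we attach a point of $\widehat Z$, its \textit{rotation number}, which is transported \textit{exactly} by $H$. Near the origin of the torus such an exact transport is ruled out by the mechanism of the Hausdorff paradox.

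\smallskip

The one recent result on which the proof depends is the theorem of Alekseev, Liu and Thom that commutants with spectral gap are internal, stated as Theorem \ref{ALT} below. We do not use \cite{MIP} or any non-hyperlinear group. Several ideas have predecessors in the theory of sofic groups. The decomposition into cells is a form of Kun's expander decomposition \cite{Kun}. The device of multiplying approximate solutions and then repairing the product is due to Kun and Thom \cite{KT}; see also \cite{AT}. Burton and Juschenko \cite{BJ} used it to give exact orders to central elements in sofic approximations of de Cornulier's block triangular groups \cite{Cornulier}, which resemble \eqref{P}. Central subgroups are lifted in a similar spirit in \cite{PS}. What we add is the passage from unitary models to finite sets through the center of a commutant, a stability theorem for equivariant maps into a torus, and the rotation number.

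\smallskip

We begin with the facts we need about QWEP and about the group $P$. We then discuss internal subalgebras, prove the stability theorem and construct rotation numbers. The second section contains the proofs of the results above.

\section{Preliminaries}

Throughout, $\omega$ is a free ultrafilter on $\bb N$. A statement holds for \textit{most} $j$ if it holds on a set belonging to $\omega$. Limits in $j$ are taken along $\omega$ when an ultraproduct is under discussion. We often use the following principle: if a quantity tends to zero for every sequence of choices, then its supremum over the choices tends to zero. To see this, choose near maximizers.

\subsection{QWEP}\label{qwep}
The following facts are due to Kirchberg \cite{Kirchberg}; see also \cite{Ozawa}, \cite{Pisier}.
\begin{enumerate}
\item QWEP passes to quotients, matrix algebras, corners, biduals and w.r.i.\ subalgebras, in particular to ranges of conditional expectations.
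\item A von Neumann algebra with separable predual and a faithful normal tracial state is QWEP if and only if it has a trace preserving embedding into a tracial ultraproduct of matrix algebras.
\item A von Neumann algebra is QWEP if and only if its predual is finitely representable in the trace class.
\end{enumerate}
By (1), if $C^*_r(\Gamma)$ is QWEP, then so are $C^*_r(\Gamma_0)$ and $\pi(\Gamma_0)''$ for every subgroup $\Gamma_0$ and every tempered representation $\pi$ of $\Gamma_0$.

\subsection{The group $P$ and its representations}
We regard $G$ and $H$ as commuting block diagonal subgroups of $P$. Let $K$ be the subgroup defined by $h=1$, and $K_0$ the subgroup defined by $g=1$, $h=1$. Thus $K=K_0\rtimes G$ and $P=K\rtimes H$. The upper right block is a central subgroup $V=\Lambda\otimes\bb Z^m$ of $K_0$, on which $(g,h)$ acts by $v\otimes z\mapsto gv\otimes hz$. We identify $Z=e_0\otimes\bb Z^m$ with $\bb Z^m$. It is central in $K$, and $(h\theta)(z)=\theta(h^{-1}z)$ for $\theta\in\widehat Z$.

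For $d\geq3$, the semidirect product of $\SL_d(\bb Z)$ with a finite sum of copies of $\bb Z^d$ and its dual has property (T) \cite{BHV}. This applies to $G\cong\bb Z^4\rtimes\SL_4(\bb Z)$, to the stabilizer $G_1\cong M_{2\times3}(\bb Z)\rtimes\SL_3(\bb Z)$ of $e_1$ in $G$, and to $K_0/V$. The group $K_0$ is a perfect central extension of $K_0/V$, so it has property (T) too \cite[Theorem 1.7.11]{BHV}. We fix a finite symmetric generating set $\Sigma$ of $G$.

\smallskip

Let $\mu$ be a $\sigma$-finite $H$-invariant Borel measure on $\widehat Z$. Let $\pi_\mu$ be the representation of $P$ induced from the multiplication representation of $Z$ on $L^2(\mu)$. It is tempered, since $Z$ is amenable. The algebra
\[
\cl N_\mu=\pi_\mu(P)''
\]
is the twisted crossed product of $\pi_\mu(Z)''=L^\infty(\widehat Z,\mu)$ by $P/Z$. It carries the faithful normal semifinite trace obtained by composing $\mu$ with the canonical expectation. When $\mu$ is a probability measure, $\cl N_\mu$ is the GNS algebra of $\tau_\mu$.

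\subsection{Internal subalgebras}
Let $\cl M=\prod_\omega M_{d_j}$ be a tracial ultraproduct. A subalgebra is \textit{internal} if it equals $\prod_\omega\cl A_j$ for unital $*$-subalgebras $\cl A_j\subseteq M_{d_j}$. Its trace preserving conditional expectation is then induced by those onto the $\cl A_j$.

\begin{theorem}[Alekseev, Liu, Thom {\cite[Theorem B]{ALT}}]\label{ALT}
Let $t_1,\dots,t_r\in\cl M$ be unitaries and $\cl Q=\{t_1,\dots,t_r\}'\cap\cl M$. Suppose that there is $c>0$ with
\[
\|x-E_{\cl Q}(x)\|_2^2\leq c\sum_i\|[t_i,x]\|_2^2\qquad(x\in\cl M).
\]
Then $\cl Q$ is internal.
\end{theorem}

In particular the commutant of the image of a group with property (T) is internal.

\begin{proposition}\label{internal}
Let $\pi:K\to U(\cl M)$ be a homomorphism. Let $\cl D$ be the center of $\pi(K_0)'\cap\cl M$, and let $\cl C=\cl D\cap\pi(G)'$. Then $\cl D$ and $\cl C$ are ultraproducts of abelian subalgebras of the $M_{d_j}$. Moreover $\pi(G)$ normalizes $\cl D$, $\pi(V)\subseteq\cl D$ and $\pi(Z)\subseteq\cl C$.
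\end{proposition}

\begin{proof}
The last sentence holds because $G$ normalizes $K_0$, $V$ is central in $K_0$, and $Z$ is central in $K$. By Theorem \ref{ALT}, $\cl A=\pi(K_0)'\cap\cl M$ equals some $\prod_\omega\cl A_j$.

There are constants $r,c$ such that every $M_d$ contains unitaries $t_1,\dots,t_r$ with $\|x-\mathrm{tr}(x)\|_2^2\leq c\sum_i\|[t_i,x]\|_2^2$ for all $x$. Random unitaries work for large $d$ \cite{Hastings}, and any irreducible tuple works for the finitely many remaining $d$. Choosing such tuples in all simple summands of the $\cl A_j$, we get unitaries $t_1,\dots,t_r\in\cl A$ with
\[
\|x-E(x)\|_2^2\leq c\sum_i\|[t_i,x]\|_2^2\qquad(x\in\cl A),
\]
where $E$ is the expectation onto the ultraproduct of the centers of the $\cl A_j$. Hence this ultraproduct equals $\cl D$, and $\cl D=\cl A\cap\{t_i\}'$.

Now take the $t_i$ together with the images of finite generating sets of $K_0$ and of $G$. The commutant of this tuple is $\cl C$. Suppose all commutators of $x$ with the tuple have $2$-norm at most $\varepsilon$. Then $x$ is within $O(\varepsilon)$ of $E_{\cl A}(x)$ by property (T) of $K_0$. The latter is within $O(\varepsilon)$ of $E_{\cl D}(x)$ by the last display. This in turn is within $O(\varepsilon)$ of $E_{\cl C}(x)$ by property (T) of $G$, applied to $L^2(\cl D)$. So $\cl C$ is internal by Theorem \ref{ALT}. We have just seen that the center of an internal algebra is the ultraproduct of the centers. As $\cl C$ is abelian, its coordinate algebras may therefore be taken abelian.
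\end{proof}

An abelian subalgebra of $M_{d_j}$ is $L^\infty(X_j,\nu_j)$ for a finite probability space, with $\nu_j$ given by the trace. Maps between internal abelian algebras come from maps of these spaces.

\begin{lemma}\label{points}
Let $\cl D=\prod_\omega L^\infty(X_j,\nu_j)$ and $\cl C=\prod_\omega L^\infty(T_j)$ be internal abelian subalgebras of $\cl M$.
\begin{enumerate}
\item If $w\in\cl M$ is unitary and $w\cl Cw^*\subseteq\cl D$, then there are maps $\sigma_j:X_j\to T_j$ such that $wfw^*=(f_j\circ\sigma_j)$ for every $f=(f_j)\in\cl C$.
\item If $\sigma_j,\sigma_j':X_j\to T_j$ satisfy $\|f_j\circ\sigma_j-f_j\circ\sigma_j'\|_2\to0$ for every bounded sequence $(f_j)$, then $\nu_j(\sigma_j\neq\sigma_j')\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Lift $w$ to unitaries $w_j$, and let $E_j$ be the expectation onto $L^\infty(X_j)$. For $t\in T_j$ put $q_t=w_j1_tw_j^*$ and $a_t=E_j(q_t)$. Then $a_t\geq0$ and $\sum_ta_t=1$. Averaging over independent signs $\epsilon_t$ gives
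\[
\int\big(1-\max_ta_t\big)\,d\nu_j\leq 1-\int\sum_ta_t^2\,d\nu_j=\sum_t\|q_t-a_t\|_2^2=\bb E\,\Big\|(\mathrm{id}-E_j)\sum_t\epsilon_tq_t\Big\|_2^2 .
\]
The right side tends to zero because $w\cl Cw^*\subseteq\cl D$. Let $\sigma_j(x)$ be a $t$ which maximizes $a_t(x)$. Then pointwise
\[
|E_j(w_jf_jw_j^*)-f_j\circ\sigma_j|\leq2\|f_j\|_\infty\big(1-\max_ta_t\big),
\]
and the claim follows.

(2) If $f_j$ has independent random signs as values, the expectation of $\|f_j\circ\sigma_j-f_j\circ\sigma_j'\|_2^2$ is $2\nu_j(\sigma_j\neq\sigma'_j)$.
\end{proof}

\subsection{Equivariant homomorphisms}
In this subsection $(\cl D,\tau)$ is any abelian von Neumann algebra with a faithful normal state and a state preserving action $\alpha$ of $G$. For homomorphisms $u,u':\Lambda\to U(\cl D)$ put
\[
d(u,u')=\max_{i}\|u(e_i)-u'(e_i)\|_2,\qquad \df(u)=\max_{s\in\Sigma,\ i}\|\alpha_s(u(e_i))-u(se_i)\|_2 .
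\]
Under pointwise multiplication $d$ is invariant and $\df$ is subadditive. The homomorphisms of defect zero are the equivariant ones. They form a group, which we denote by $\cl E(\cl D)$.

Call a vector $v$, respectively a pair $(v,v')$, \textit{unimodular} if $(e_0,v)$, respectively $(e_0,v,v')$, extends to a basis of $\Lambda$. The group $G$ is transitive on unimodular vectors and on unimodular pairs. Call $p\in\Lambda$ \textit{admissible for} $v\in\Lambda$ if some homomorphism $\ell:\Lambda\to\bb Z$ has $\ell(e_0)=\ell(v)=0$ and $\ell(p)=1$. Admissible vectors exist for every $v$, and both $p$ and $v+p$ are then unimodular.

\begin{lemma}\label{gap}
Suppose that $\alpha$ is ergodic. Then $u(e_0)$ is a scalar for each $u\in\cl E(\cl D)$, and distinct elements of $\cl E(\cl D)$ have distance at least $1/2$.
\end{lemma}

\begin{proof}
The first claim holds because $G$ fixes $e_0$. Let $u\in\cl E(\cl D)$ with $d(u,1)<1/2$. Each $v$ is a difference of two vectors in the orbit $Ge_1$, so $\|u(v)-1\|_2\leq2d(u,1)<1$. The averages of $u(v)$ over large cubes converge in $2$-norm to the largest projection $q$ on which all $u(v)$ equal $1$. Hence $\|q-1\|_2<1$ and $q\neq0$. Since $q$ is invariant, $q=1$.
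\end{proof}

The next result is the stability theorem. Its second step is the familiar averaging argument for almost representations of amenable groups \cite{Kazhdan}, \cite{BOT}.

\begin{proposition}\label{stability}
There is a constant $C_0$, independent of $\cl D$ and $\alpha$, such that every homomorphism $u:\Lambda\to U(\cl D)$ is within distance $C_0\sqrt{\df(u)}$ of $\cl E(\cl D)$.
\end{proposition}

\begin{proof}
Put $\delta=\df(u)$; we may suppose $\delta\leq1$. Replacing $\cl D$ by a separable invariant subalgebra, we may write $\cl D=L^\infty(\Omega,\tau)$ for a standard probability space on which $G$ acts. Below, $C$ denotes various constants depending only on $\Sigma$, and $x\approx y$ means $\|x-y\|_2\leq C\delta$. For any fixed finite set of pairs $(g,v)$ we have $\alpha_g(u(v))\approx u(gv)$. The task is to obtain estimates which are uniform in $g$ and $v$.

\smallskip

\textit{Step 1.} By property (T) of $G_1$, there is a $G_1$-invariant element of $\cl D$ within $C\delta$ of $u(e_1)$. Its phase is a $G_1$-invariant unitary $f\approx u(e_1)$. For unimodular $v=ge_1$ define $f_v=\alpha_g(f)$. We have $f_{e_1+e_2}\approx f_{e_1}f_{e_2}$, since both sides are close to $u(e_1+e_2)$. Applying $\alpha_g$ we get
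\begin{equation}\label{pair}
f_{v+v'}\approx f_vf_{v'}\quad\text{for all unimodular pairs }(v,v').
\end{equation}

For $p$ admissible for $v$ put $c(v,p)=f_{v+p}f_p^*$. We claim that $c(v,p)\approx c(v,p')$ for any two admissible $p,p'$. As $\Lambda$ has rank five, some surjection $\ell:\Lambda\to\bb Z$ vanishes on $e_0,v,p,p'$. Choose $p''$ with $\ell(p'')=1$. Then $p''$ is admissible for $v$, and the pairs $(v+p,p'')$ and $(v+p'',p)$ are unimodular. By \eqref{pair},
\[
f_{v+p}f_{p''}\approx f_{v+p+p''}\approx f_{v+p''}f_p .
\]
So $c(v,p)\approx c(v,p'')$, and likewise $c(v,p')\approx c(v,p'')$. This proves the claim.

For each $v$ choose one admissible $p$ and put $c_v=c(v,p)$. Given $v,v'$, take $\ell$ vanishing on $e_0,v,v'$ and $p$ with $\ell(p)=1$. Then $c(v+v',p)=c(v,v'+p)\,c(v',p)$. Also $\alpha_g(c(v,p))=c(gv,gp)$. By the claim, uniformly in $v,v'\in\Lambda$ and $g\in G$,
\begin{equation}\label{uniform}
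c_{v+v'}\approx c_vc_{v'},\qquad \alpha_g(c_v)\approx c_{gv},\qquad c_{e_i}\approx u(e_i).
\end{equation}

\smallskip

\textit{Step 2.} Let $\varphi(v)$ be the weak* mean of $p\mapsto c_{v+p}c_p^*$ with respect to an invariant mean on $\Lambda$. Then $\varphi:\Lambda\to\cl D$ is positive definite, $\varphi(0)=1$, and $\varphi(v)\approx c_v$ uniformly. By Bochner's theorem, $\varphi(v)(x)=\int\chi(v)\,dm_x(\chi)$ for a measurable field of probability measures $m_x$ on $\widehat\Lambda$. Let $a(x)$ be the largest mass of a point under $m_x$. By Wiener's lemma,
\[
\int a\,d\tau\ \geq\ \int\sum_\chi m_x(\{\chi\})^2\,d\tau(x)\ \geq\ \inf_v\|\varphi(v)\|_2^2\ \geq\ 1-C\delta .
\]
Let $\xi(x)\in\widehat\Lambda$ be the point of mass $a(x)$ when $a(x)>1/2$, and the trivial character otherwise. Then $u'(v)(x)=\xi(x)(v)$ defines a homomorphism $u':\Lambda\to U(\cl D)$ with $|u'(v)-\varphi(v)|\leq4(1-a)$. Thus
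\begin{equation}\label{hom}
\|u'(v)-c_v\|_2\leq C\sqrt\delta\qquad(v\in\Lambda).
\end{equation}

\smallskip

\textit{Step 3.} The group $G$ acts diagonally on $\Omega\times\widehat\Lambda$. The translate by $g$ of the graph of $\xi$ is the graph of a map $g\xi$, which corresponds to the homomorphism $v\mapsto\alpha_g(u'(g^{-1}v))$. By \eqref{uniform} and \eqref{hom}, this homomorphism is within $C\sqrt\delta$ of $u'$ at every $v$. Averaging the squared distance over large cubes, orthogonality of characters gives
\[
2\,\tau(g\xi\neq\xi)\leq C\delta\qquad(g\in G).
\]
Let $R$ be the union of the graphs of all $g\xi$, equipped with $\tau$ times counting measure on the fibers. The action of $G$ preserves this measure, and it moves the indicator function $1_\xi\in L^2(R)$ of the graph of $\xi$ by at most $C\sqrt\delta$. Let $\psi$ be the vector of least norm in the closed convex hull of the orbit of $1_\xi$. It is invariant and non-negative, its sums over fibers are at most $1$, and $\|\psi-1_\xi\|_2\leq C\sqrt\delta$.

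Consequently $\{\psi>1/2\}$ is the graph of an equivariant map defined on an invariant subset of $\Omega$. Extend this map by the trivial character. The result is equivariant, and it agrees with $\xi$ outside a set of measure at most $4\|\psi-1_\xi\|_2^2$. It defines $u''\in\cl E(\cl D)$ with $d(u',u'')\leq C\sqrt\delta$. Together with \eqref{uniform} and \eqref{hom} this finishes the proof.
\end{proof}

\subsection{Rotation numbers}
A \textit{system} is a sequence of finite probability spaces $(X_j,\nu_j)$ with maps $\sigma_{g,j}:X_j\to X_j$, $g\in G$, such that $\|(\sigma_{g,j})_*\nu_j-\nu_j\|\to0$ and
\[
\alpha_g((f_j))=(f_j\circ\sigma_{g,j})
\]
is an action of $G$ on $\cl D=\prod_\omega L^\infty(X_j,\nu_j)$. The system is \textit{ergodic} if $\alpha$ is. A \textit{morphism} from a second system $(X_j',\nu_j')$ to this one is a sequence of maps $\sigma_j:X_j'\to X_j$ such that $\|(\sigma_j)_*\nu_j'-\nu_j\|\to0$ and the embedding $(f_j)\mapsto(f_j\circ\sigma_j)$ is equivariant. Since $\Lambda$ is free abelian, every homomorphism $u:\Lambda\to U(\cl D)$ lifts to homomorphisms $u_j:\Lambda\to U(L^\infty(X_j))$. We write $u=(u_j)$.

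\smallskip

Now consider a single finite probability space $X$ with maps $\sigma_s:X\to X$, $s\in\Sigma$. The distance $d$ and the defect make sense for homomorphisms $u:\Lambda\to U(L^\infty(X))$, with $\alpha_s(f)=f\circ\sigma_s$. These homomorphisms form a compact space. Given $u$, define its \textit{corrected powers} as follows: $u^{(0)}=1$, and $u^{(k+1)}$ is a homomorphism of least defect in the ball
\[
\{u':d(u',u^{(k)}u)\leq1/4\}.
\]
Let $\rot(u)\in\bb T$ be a point where the lower semicontinuous function
\[
\rho\longmapsto\sup_{k\geq0}\|u^{(k)}(e_0)-\rho^k\|_2
\]
is minimal. The choices are made once and for all. Thus $\rot(u)$ depends only on $u$, on the probability space $X$ and on the maps $\sigma_s$. What matters in the next proposition is that (2) and (3) are exact equalities.

\begin{proposition}\label{rotation}
Let $u=(u_j)\in\cl E(\cl D)$, where $\cl D$ is the algebra of an ergodic system.
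\begin{enumerate}
\item $\rot(u_j)\to u(e_0)$.
\item If $u=u'u''$ in $\cl E(\cl D)$, then $\rot(u_j)=\rot(u'_j)\rot(u''_j)$ for most $j$, whichever lifts are used. In particular two lifts of $u$ have the same rotation number for most $j$.
\item If $(\sigma_j)$ is a morphism from an ergodic system to the given one, then $\rot(u_j\circ\sigma_j)=\rot(u_j)$ for most $j$.
\end{enumerate}
\end{proposition}

\begin{proof}
Bold letters denote arbitrary, possibly unbounded, sequences $\mathbf k=(k_j)$ of non-negative integers. A \textit{power family} for $u$ is a family of homomorphisms $u_j^{(k)}$, $k\geq0$, with $u_j^{(0)}=1$, such that $u^{\mathbf k}:=(u_j^{(k_j)})$ satisfies
\[
u^{\mathbf k}\in\cl E(\cl D)\quad\text{and}\quad u^{\mathbf k+1}=u^{\mathbf k}u\qquad\text{for every }\mathbf k .
\]

\textit{The corrected powers of the $u_j$ form a power family.} We first show that $\sup_k\df(u_j^{(k)})\to0$. If not, there is $\eta>0$ with $C_0\sqrt\eta<1/4$ such that, for most $j$, there is a least $l_j$ with $\df(u_j^{(l_j+1)})>\eta$. Then $(u_j^{(l_j)}u_j)$ has defect at most $\eta$. By Proposition \ref{stability} it has distance less than $1/4$ from some $u'\in\cl E(\cl D)$. For most $j$ the lift $u_j'$ lies in the ball used to define $u_j^{(l_j+1)}$, and $\df(u'_j)<\eta$. This contradicts the choice of $u_j^{(l_j+1)}$. So $u^{\mathbf k}\in\cl E(\cl D)$ for all $\mathbf k$. Since $d(u^{\mathbf k+1},u^{\mathbf k}u)\leq1/4$, Lemma \ref{gap} gives $u^{\mathbf k+1}=u^{\mathbf k}u$.

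\smallskip

\textit{The element $u^{\mathbf k}$ does not depend on the power family.} Dividing one family by another, it suffices to treat $u=1$. If $u^{\mathbf k}\neq1$, then $d(u^{\mathbf k},1)\geq1/2$. So for most $j$ there is a least $l_j$ with $d(u_j^{(l_j+1)},1)>1/4$. Then $d(u^{\mathbf l},1)\leq1/4$, whence $u^{\mathbf l}=1$ and $u^{\mathbf l+1}=1$. This contradicts $d(u^{\mathbf l+1},1)\geq1/4$.

Products of power families are power families, and so are their pull-backs under a morphism. For fixed $\mathbf l$, the homomorphisms $u_j^{(k+l_j)}(u_j^{(l_j)})^{-1}$ form another power family for $u$. By uniqueness we get
\begin{equation}\label{laws}
(u'u'')^{\mathbf k}=(u')^{\mathbf k}(u'')^{\mathbf k},\qquad (u\circ\sigma)^{\mathbf k}=u^{\mathbf k}\circ\sigma,\qquad u^{\mathbf k+\mathbf l}=u^{\mathbf k}u^{\mathbf l}.
\end{equation}

\smallskip

\textit{We have}
\begin{equation}\label{rotformula}
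u^{\mathbf k}(e_0)=\lim_\omega\ \rot(u_j)^{k_j}\qquad\text{\textit{for every }}\mathbf k .
\end{equation}
Use the corrected powers, and let $\zeta_j(k)\in\bb T$ be a point nearest to $u_j^{(k)}(e_0)$ in $2$-norm. Each $u^{\mathbf k}(e_0)$ is a scalar, so $\sup_k\|u_j^{(k)}(e_0)-\zeta_j(k)\|_2\to0$. By the last identity in \eqref{laws},
\[
\zeta_j(k+l)=\zeta_j(k)\zeta_j(l)e^{ic_j(k,l)}\quad\text{with }c_j\text{ real and }\sup_{k,l}|c_j(k,l)|\to0 .
\]
The identity $c_j(k,l)+c_j(k+l,p)=c_j(l,p)+c_j(k,l+p)$ holds modulo $2\pi$, hence exactly for most $j$. Let $b_j(k)$ be a Banach limit of $p\mapsto c_j(k,p)$. Then $c_j(k,l)+b_j(k+l)=b_j(k)+b_j(l)$. So $k\mapsto\zeta_j(k)e^{ib_j(k)}$ is multiplicative, and equals $\rho_j^k$ for some $\rho_j\in\bb T$. It follows that $\sup_k\|u_j^{(k)}(e_0)-\rho_j^k\|_2\to0$. The same is then true of the minimizer $\rot(u_j)$, and \eqref{rotformula} follows.

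\smallskip

Taking $k_j=1$ gives (1). Finally, if $\lim_\omega\rho_j^{k_j}=\lim_\omega(\rho_j')^{k_j}$ for every $\mathbf k$, then $\rho_j=\rho'_j$ for most $j$. Indeed every point of $\bb T\setminus\{1\}$ has a power with non-positive real part. So (2) and (3) follow from \eqref{laws} and \eqref{rotformula}.
\end{proof}

\section{Proof of the Main Results}

All the negative results come from the following theorem, in which the measure may be infinite.

\begin{theorem}\label{key}
Let $\mu$ be a $\sigma$-finite $H$-invariant Borel measure on $\widehat Z$, and let $B$ be a Borel set with $\mu(B)=1$. If $\cl N_\mu$ is QWEP, then there are finitely supported probability measures $\mu_j$ on $\widehat Z$ which converge weakly to $\mu|_B$ and satisfy
\[
\limsup_j\|h\mu_j-\mu_j\|\leq\mu(B\triangle hB)\qquad(h\in H).
\]
\end{theorem}

\begin{proof}
\textit{Step 1. The matrix model.} By Section \ref{qwep}, the corner $1_B\cl N_\mu1_B$ is a unital subalgebra of some $\cl M=\prod_\omega M_{d_j}$, with the same trace. The projection $1_B$ commutes with $\pi_\mu(K)$, so $\pi(\gamma)=\pi_\mu(\gamma)1_B$ is a homomorphism $K\to U(\cl M)$. Let $\cl C\subseteq\cl D$ be as in Proposition \ref{internal}. Note that $L^\infty(B,\mu)=\pi(Z)''\subseteq\cl C$.

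For $h\in H$ we complete the partial isometry $1_B\pi_\mu(h)1_B$ to a unitary. Enumerate $H$, starting with $h$. Define $B_k$, $k\in H$, inductively as the set of those $\theta\in B\cap kB$ such that $\theta$ lies in no earlier $B_{k'}$ and $k^{-1}\theta$ lies in no earlier $k'^{-1}B_{k'}$. The sets $B\setminus\bigcup B_k$ and $B\setminus\bigcup k^{-1}B_k$ meet no common orbit. They also have the same measure inside each invariant Borel set. Hence both are null, and
\[
w_h=\sum_k1_{B_k}\pi_\mu(k)
\]
is a unitary of the corner. It commutes with $\pi(G)$. It normalizes $\pi(K_0)''$, because each $k$ normalizes $K_0$ and $L^\infty(B,\mu)$ is central in $\pi(K_0)''$. So $w_h$ normalizes $\cl D$ and $\cl C$. Since $B_h=B\cap hB$,
\begin{equation}\label{wh}
1_{B\cap hB}\,w_h\pi(v\otimes z)w_h^*=1_{B\cap hB}\,\pi(v\otimes hz)\qquad(v\in\Lambda,\ z\in\bb Z^m).
\end{equation}
For $g\in G$ put $w_g=\pi(g)$.

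\smallskip

\textit{Step 2. Cells.} Write $\cl D=\prod_\omega L^\infty(X_j,\nu_j)$. By Lemma \ref{points}(1) with $w=1$, there are partitions $Y_j$ of $X_j$ such that $\cl C=\prod_\omega L^\infty(Y_j,\nu_j)$. We call the elements $y\in Y_j$ \textit{cells}. Let $\nu^y$ be the conditional probability on $y$, and $\|\cdot\|_y$ the norm of $L^2(\nu^y)$. The expectation $E_{\cl C}$ acts on $\cl D$ by averaging over cells. We drop the index $j$ from maps.

For $\gamma\in G\cup H$, Lemma \ref{points}(1) gives maps $\sigma_\gamma:X_j\to X_j$ and $\beta_\gamma:Y_j\to Y_j$ which implement conjugation by $w_\gamma$ on $\cl D$ and on $\cl C$, respectively. We take $\sigma_1=\mathrm{id}$, and $\beta_g=\mathrm{id}$ for $g\in G$. By Lemma \ref{points}(2), after changing $\sigma_\gamma$ on sets of measure tending to zero, we have $\sigma_\gamma(y)\subseteq\beta_\gamma(y)$ for every cell $y$. Since conjugation preserves the trace of every element of $\cl C$,
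\begin{equation}\label{beta}
\|(\beta_\gamma)_*\nu_j-\nu_j\|\to0 .
\end{equation}

Lift $\pi|_V$ to homomorphisms $\pi_j:V\to U(L^\infty(X_j))$, and put $u_{z}(v)=\pi_j(v\otimes z)$. Choose sets $Y_j^h\subseteq Y_j$ which represent the projection $1_{B\cap hB}\in\cl C$. By property (T) of $G$ there is $c>0$ with
\begin{equation}\label{poincare}
\|f-E_{\cl C}(f)\|_2^2\leq c\sum_{s\in\Sigma}\|w_sfw_s^*-f\|_2^2\qquad(f\in\cl D).
\end{equation}

\smallskip

\textit{Step 3. Good cells.} Consider the following functions of $y\in Y_j$, where $\gamma\in G\cup H$, $g,g'\in G$, $h\in H$, $v\in\Lambda$ and $z\in\bb Z^m$:
\begin{enumerate}
\item[(a)] $\|(\sigma_\gamma)_*\nu^y-\nu^{\beta_\gamma(y)}\|$;
\item[(b)] $\nu^y(\sigma_{g'}\circ\sigma_g\neq\sigma_{gg'})$ and $\nu^y(\sigma_g\circ\sigma_h\neq\sigma_h\circ\sigma_g)$;
\item[(c)] $\|u_z(v)\circ\sigma_g-u_z(gv)\|_y$ and $1_{Y_j^h}(y)\,\|u_z(v)\circ\sigma_h-u_{hz}(v)\|_y$;
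\item[(d)] $\max_{|f|\leq1}\big(\|f-\nu^y(f)\|_y^2-c\sum_{s\in\Sigma}\|f\circ\sigma_s-f\|_y^2\big)$.
\end{enumerate}
They take values in $[0,2]$. We claim that the integral of each with respect to $\nu_j$ tends to zero.

For (b) this is Lemma \ref{points}(2). For (c) it follows from \eqref{wh} and the identity $w_g\pi(v\otimes z)w_g^*=\pi(gv\otimes z)$. For (d), assemble maximizers from all cells into one function on $X_j$ and apply \eqref{poincare}.

For (a), apply Lemma \ref{points} also to $w_\gamma^*$. It shows that $\beta_\gamma$ has a left inverse on a set $I_j\subseteq Y_j$ of measure tending to one, so $\beta_\gamma$ is injective on $I_j$. We can therefore choose one function $f_j$ on $X_j$ with $|f_j|\leq1$ such that, for all $y\in I_j$, the number in (a) equals
\[
\nu^y(f_j\circ\sigma_\gamma)-\nu^{\beta_\gamma(y)}(f_j).
\]
As a function of $y$, this expression represents $E_{\cl C}(w_\gamma fw_\gamma^*)-w_\gamma E_{\cl C}(f)w_\gamma^*$. That element is zero, since $w_\gamma$ normalizes $\cl C$. The claim is proved.

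Enumerate these countably many functions as $q_j^1,q_j^2,\dots$, and put $q_j=\sum_i2^{-i}q_j^i$. Then $\varepsilon_j=\int q_j\,d\nu_j\to0$. Call $y$ \textit{good} if $q_j(y)\leq\sqrt{\varepsilon_j}$. The good cells have total measure tending to one, and each of the functions (a)--(d) tends to zero uniformly on them. This has two consequences.

First, any sequence $(y_j)$ of good cells, with the measures $\nu^{y_j}$ and the maps $\sigma_g$, is a system by (a) and (b). It is ergodic by (d). The restrictions $u_z|_{y_j}$ define an equivariant homomorphism by (c).

Second, suppose in addition that $y_j\in Y_j^h$ and that $\beta_h(y_j)$ is good. Then $\sigma_h$ is a morphism from $(y_j)$ to $(\beta_h(y_j))$, by (a) and (b). By (c), it pulls $(u_z|_{\beta_h(y_j)})$ back to $(u_{hz}|_{y_j})$.

\smallskip

\textit{Step 4. The measures.} Let $z_1,\dots,z_m$ be the basis of $Z=\bb Z^m$. Define $\rho_j:Y_j\to\widehat Z$ by
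\[
\rho_j(y)(z_i)=\rot(u_{z_i}|_y)\qquad(1\leq i\leq m),
\]
and let $\mu_j=(\rho_j)_*\nu_j$. By Proposition \ref{rotation}(2), for any sequence of good cells $y_j$ and any $z\in Z$,
\begin{equation}\label{additive}
\rho_j(y_j)(z)=\rot(u_z|_{y_j})\quad\text{for most }j .
\end{equation}
Proposition \ref{rotation}(1) now shows that $\|u_z(e_0)-\rho_j(y)(z)\|_y\to0$ uniformly over good cells $y$. Integrating, we get
\[
\int\theta(z)\,d\mu_j(\theta)\longrightarrow\tau(\pi(e_0\otimes z))=\int_B\theta(z)\,d\mu(\theta).
\]
Thus $\mu_j\to\mu|_B$ weakly.

Fix $h\in H$, and let $S_j$ be the set of good $y\in Y_j^h$ for which $\beta_h(y)$ is good. By \eqref{beta}, $\nu_j(S_j)\to\mu(B\cap hB)$. For any choice of $y_j\in S_j$, Proposition \ref{rotation}(2),(3) and \eqref{additive} give, for most $j$ and all $i$,
\[
\rho_j(\beta_h(y_j))(z_i)=\rot(u_{z_i}|_{\beta_h(y_j)})=\rot(u_{hz_i}|_{y_j})=\rho_j(y_j)(hz_i).
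\]
The choice of $y_j$ was arbitrary. So for most $j$ we have the exact equality
\[
\rho_j\circ\beta_h=h^{-1}\circ\rho_j\quad\text{on all of }S_j .
\]
It follows that, for most $j$,
\[
\|h\mu_j-\mu_j\|=\|h^{-1}\mu_j-\mu_j\|\leq2(1-\nu_j(S_j))+\|(\beta_h)_*\nu_j-\nu_j\| .
\]
The right side tends to $2(1-\mu(B\cap hB))=\mu(B\triangle hB)$. As $H$ and $Z$ are countable, a diagonal subsequence converts these limits along $\omega$ into the assertion of the theorem.
\end{proof}

To contradict the conclusion of Theorem \ref{key} we use a form of the Hausdorff paradox.

\begin{lemma}\label{paradox}
Let a free group with basis $h_1,h_2$ act linearly on $\bb R^m$, preserving a lattice $L$. Suppose that every non-zero vector has an amenable stabilizer. Then there is an open neighborhood $U$ of $0$ in $\bb R^m/L$ with the following property. If $\mu_j$ are finitely supported probability measures on $\bb R^m/L$ with $\mu_j(U\setminus\{0\})\to1$, then
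\[
\liminf_j\ \max_{i=1,2}\|h_i\mu_j-\mu_j\|\geq2-\sqrt3 .
\]
\end{lemma}

\begin{proof}
Let $U$ be the image of an open ball $\widetilde U$ about $0$ which is so small that $\widetilde U\cup h_1\widetilde U\cup h_2\widetilde U$ injects into the torus. After restricting and normalizing, we may suppose that $\mu_j$ is carried by $U\setminus\{0\}$. Its lift $\widetilde\mu_j$ to $\widetilde U$ has $\|h_i\widetilde\mu_j-\widetilde\mu_j\|=\|h_i\mu_j-\mu_j\|$. Let $\xi=\sqrt{\widetilde\mu_j}\in\ell^2(\bb R^m\setminus\{0\})$. Then
\[
2-2\langle h_i\xi,\xi\rangle=\|h_i\xi-\xi\|^2\leq\|h_i\mu_j-\mu_j\| .
\]
The representation on $\ell^2(\bb R^m\setminus\{0\})$ is tempered, because the stabilizers are amenable. By Kesten's theorem \cite{Kesten}, $h_1+h_1^{-1}+h_2+h_2^{-1}$ has norm at most $2\sqrt3$ there. Hence $\langle h_i\xi,\xi\rangle\leq\sqrt3/2$ for at least one $i$.
\end{proof}

In both examples below we use the ring $\cl O=\bb Z[\sqrt2]$, with Galois conjugation $x\mapsto\bar x$. The map $x\mapsto(x,\bar x)$ embeds $\cl O^d$ as a lattice in $\bb R^d\times\bb R^d$. The subspace $\bb R^d\times0$ injects into the torus $(\bb R^d\times\bb R^d)/\cl O^d$. An element $h\in\SL_d(\cl O)$ acts on this torus by $(h,\bar h)$. We identify the torus with $\widehat Z$, where $m=2d$, and so view $\SL_d(\cl O)$ as a subgroup of $\SL_{2d}(\bb Z)$.

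\begin{proof}[Proof of Theorem \ref{main}]
Take $d=2$, so that $m+8=12$. Put $t=\sqrt2-1$, and let $H$ be generated by
\[
h_1=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad h_2=\begin{pmatrix}1&0\\t&1\end{pmatrix}.
\]
Since $|\bar t|=1+\sqrt2>2$, the ping-pong lemma shows that $\bar h_1,\bar h_2$ are free generators of a free group. Hence so are $h_1,h_2$. The stabilizer of a non-zero vector of $\bb R^2\times\bb R^2$ is unipotent in one of the two copies of $\SL_2(\bb R)$, so it is abelian. Let $U$ be given by Lemma \ref{paradox}.

Let $B$ be the image of $[-r,r]^2\times0$, where $r$ is so small that $B\subseteq U$. Let $\mu$ be the image of Lebesgue measure on $\bb R^2\times0$, normalized so that $\mu(B)=1$. It is $\sigma$-finite and $H$-invariant. Each shear $h_i$ moves an area $\int_{-r}^rt|y|\,dy=tr^2$ out of the square, whose area is $4r^2$. Therefore
\[
\mu(B\triangle h_iB)=\frac t2<0.21<0.26<2-\sqrt3\qquad(i=1,2).
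\]

Suppose that $C^*_r(\SL_n(\bb Z))$ is QWEP for some $n\geq12$. Since $P\leq\SL_n(\bb Z)$ and $\pi_\mu$ is tempered, $\cl N_\mu$ is QWEP. Let $\mu_j$ be the measures given by Theorem \ref{key}. The open set $U\setminus\{0\}$ has full measure for $\mu|_B$, so $\mu_j(U\setminus\{0\})\to1$. But $\limsup_j\|h_i\mu_j-\mu_j\|\leq t/2$ for $i=1,2$. This contradicts Lemma \ref{paradox}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
(1)$\Rightarrow$(2). Apply Theorem \ref{key} with $B=\widehat Z$.

\smallskip

(2)$\Rightarrow$(3). We first arrange that each $\mu_j$ is supported on torsion points. Let $F$ be the support of $\mu_j$. Consider the maps $\iota:F\to\widehat Z$ with $\iota(h\theta)=h\iota(\theta)$ whenever $h\in H$ and $\theta,h\theta\in F$. They form a closed subgroup of the torus $\widehat Z^F$, and the inclusion map belongs to it. Torsion points are dense in any closed subgroup of a torus, so there is a torsion $\iota$ as close to the inclusion as we like. Replacing $\mu_j$ by $\iota_*\mu_j$ does not increase $\|h\mu_j-\mu_j\|$ for any $h$.

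Choose $N_j\to\infty$ such that $N_j$ annihilates the support of $\mu_j$. Let $P_j$ and $Z_j$ be the images of $P$ and $Z$ in $\SL_{m+8}(\bb Z/N_j)$, and let $\lambda_j$ be the representation of $P$ on $\ell^2(P_j)$. The function $a_j=|Z_j|\,\mu_j$ on $\widehat{Z_j}$ is a positive element of $\lambda_j(Z)''$ with normalized trace one. It defines a state $\phi_j=\mathrm{tr}(a_j\,\cdot)$ on $B(\ell^2(P_j))$. For $\gamma\in Kh$,
\[
\|\phi_j\circ\mathrm{Ad}\,\lambda_j(\gamma)-\phi_j\|=\|h\mu_j-\mu_j\|\to0 .
\]
If $\gamma\in Z$, then $\phi_j(\lambda_j(\gamma))=\int\theta(\gamma)\,d\mu_j(\theta)$. If $\gamma\notin Z$, then its image is outside $Z_j$ for large $j$, and $\phi_j(\lambda_j(\gamma))=0$. Hence a weak* cluster point of the $\phi_j$ is a $P$-central state on $B(\bigoplus_j\ell^2(P_j))$ which extends $\tau_\mu$. This means that $\tau_\mu$ is amenable.

\smallskip

(3)$\Rightarrow$(1). Every amenable trace is Connes embeddable \cite[Theorem 6.2.7]{BO}.
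\end{proof}

\begin{proof}[Proof of Theorem \ref{trace}]
Take $d=3$, so that $m+8=14$, and consider the quadratic form
\[
Q(x)=x_1^2+x_2^2+\sqrt2\,x_3^2 .
\]
It is positive definite, while its Galois conjugate has signature $(2,1)$. By the theorem of Borel and Harish-Chandra, conjugation maps $\mathrm{SO}(Q,\cl O)$ onto a lattice in $\mathrm{SO}(2,1)$. So $\mathrm{SO}(Q,\cl O)$ contains a free group $H$ of rank two. Stabilizers of non-zero vectors in $\mathrm{SO}(3)$ and in $\mathrm{SO}(2,1)$ are solvable, so Lemma \ref{paradox} provides a neighborhood $U$.

Let $\mu$ be the image of the rotation invariant probability measure on the sphere $\{Q=r^2\}\times0$, where $r>0$ is so small that $\mu$ is carried by $U\setminus\{0\}$. Explicitly,
\[
\tau_\mu(z)=\frac{\sin(r|z|)}{r|z|}\qquad(0\neq z\in Z).
\]
Here the character $z$ restricts to $e^{i\ell}$ on $\bb R^3\times0$ for a linear form $\ell$, and $|z|$ is the norm of $\ell$ with respect to $Q$. By Lemma \ref{paradox}, condition (2) of Theorem \ref{criterion} fails. Thus $\tau_\mu$ is not Connes embeddable.
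\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) Let $\Gamma_0\leq\Gamma$ be a copy of a subgroup of finite index $k$ in $\Gamma_1=\SL_{12}(\bb Z)$. If $\cl A$ were QWEP, then so would be
\[
M_k(C^*_r(\Gamma_0))\cong\ell^\infty(\Gamma_1/\Gamma_0)\rtimes_r\Gamma_1 .
\]
The uniform measure on $\Gamma_1/\Gamma_0$ gives a conditional expectation from this algebra onto $C^*_r(\Gamma_1)$. This contradicts Theorem \ref{main}.

(2) By (1), $\cl A$ is not w.r.i.\ in $\cl B$. By \cite[Theorem 0.4]{Kavruk}, a unital inclusion is w.r.i.\ if and only if no elements of the kind described in (2) exist.

(3) The algebra $\cl A$ is w.r.i.\ in $\cl A^{**}$, so $\cl A^{**}$ is not QWEP. Now apply Section \ref{qwep}(3).
\end{proof}

\begin{remark}
The number $12=5+3+4$ comes from three separate requirements. The first block has size five so that the stabilizer $G_1$ has property (T) and Step 1 of Proposition \ref{stability} has enough room. The second has size three so that $K_0$ has property (T). The third has size four so that a free group of integer matrices can preserve an irrational plane. We do not claim that $12$ is optimal. In particular the case $n=3$, which is the one named in \cite{Ozawa}, remains open.
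\end{remark}

\end{document}
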